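\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\g{\mathbf{g}}

\begin{document}

\title{On the Ramsey number of two cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r(Q_m,Q_n)$ be the least $N$ for which every red-blue colouring of $K_N$ contains a blue $m$-dimensional cube or a red $n$-dimensional cube. A simple colouring shows that $r(Q_m,Q_n)\ge 2^n+2^{m-1}-1$. Equality was known for fixed $m$ and large $n$, and a recent theorem of OpenAI gives $r(Q_m,Q_n)=O(2^n)$ for $m\le n$. We prove that equality holds for every $m\le n-n^{9/10}$ once $n$ is large. More generally, $Q_n$ is Ramsey good with respect to a wide class of bipartite graphs of exponential size. We also show that every bipartite graph of density $1/2$ with parts of size $2^{n+o(n)}$ contains $Q_n$, and give a density condition that forces a spanning cube.
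\end{abstract}

\maketitle

\section{Introduction}

Burr and Erd\H{o}s raised two questions about the Ramsey numbers of the hypercube $Q_n$, the graph on $\{0,1\}^n$ in which two vertices are adjacent when they differ in one coordinate. One concerns a cube against a cube~\cite{BE75}, and the other a cube against a fixed clique~\cite{BE83}. The first has been answered up to a constant factor, and the second exactly. In this paper we obtain an exact answer for two cubes, provided that their dimensions are not extremely close.

For graphs $H$ and $F$, write $r(H,F)$ for the least $N$ such that every red-blue colouring of $E(K_N)$ contains a blue $H$ or a red $F$. Let $\sigma(H)$ be the smallest size of a colour class in a proper $\chi(H)$-colouring of $H$. Burr~\cite{Burr} observed that if $F$ is connected and $v(F)\ge\sigma(H)$, then
\begin{equation}\label{eq:good}
r(H,F)\ge\big(\chi(H)-1\big)\big(v(F)-1\big)+\sigma(H).
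\end{equation}
To see this, take $\chi(H)-1$ red cliques of size $v(F)-1$ and one of size $\sigma(H)-1$, with blue edges between them. The graph $F$ is called \emph{$H$-good} if equality holds. For fixed $H$, many large sparse graphs with poor expansion are known to be $H$-good; see~\cite{ABS,NR}.

The cube has unbounded average degree and is not covered by these results. Conlon, Fox, Lee and Sudakov~\cite{CFLS} proved that $r(K_s,Q_n)=O_s(2^n)$. Fiz Pontiveros, Griffiths, Morris, Saxton and Skokan then found the asymptotic value of $r(K_3,Q_n)$~\cite{FGMSS1}, and went on to show that $Q_n$ is $H$-good for every fixed $H$ and all large $n$~\cite{FGMSS2}. These proofs work inside sets in which the blue density tends to zero. If $H$ has degrees of order $n$, as a second cube may, then there need not be any large set of this kind.

For the diagonal problem, dependent random choice gives $r(Q_n,Q_n)=O(4^n)$; see~\cite{FS,CFS}. Tikhomirov~\cite{Tik} improved this by an exponential factor, and in 2026 OpenAI~\cite{OAI} proved that $r(Q_n,Q_n)\le C2^n$, with no explicit value of $C$. To our knowledge this is also the best previous bound on $r(Q_m,Q_n)$ when $m$ is, say, $0.9n$. Our main result is that~\eqref{eq:good} is sharp almost up to the diagonal.

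\begin{thm}\label{thm:main}
If $n$ is sufficiently large and $1\le m\le n-n^{9/10}$, then
\[
r(Q_m,Q_n)=2^n+2^{m-1}-1.
\]
\end{thm}

Throughout the paper $n$ exceeds an absolute constant, and
\[
\eps:=n^{-1/9}.
\]
The only properties of $Q_m$ that we need are a mild bound on its degree and a Tur\'an-type estimate.

\begin{thm}\label{thm:general}
Let $H$ be a bipartite graph with $1\le\Delta(H)\le2^{\eps n/5}$. Suppose that $H$ is contained in every bipartite graph of density at least $1/2-\eps$ whose parts have size at least $2^{(1-\eps)n}$. Then $r(H,Q_n)=2^n+\sigma(H)-1$.
\end{thm}

Conlon, Fox and Sudakov~\cite[Theorem~4.7]{CFS} showed that a bipartite graph $H$ of maximum degree $d\ge2$ lies in every bipartite graph of density $\alpha$ with parts of size at least $16d^{1/d}\alpha^{-d}v(H)$. Hence $Q_n$ is $H$-good for \emph{every} bipartite $H$ with at least one edge and
\[
\Delta(H)+\log_2v(H)\le n-n^{9/10}.
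\]
The range of degrees here is optimal up to a constant factor. Indeed, if each edge of $K_{2^{n+1}}$ is red with probability $1/5$, then by the first moment method there is usually no red $Q_n$ and no blue $K_{7n,7n}$.

For $H=Q_m$ that criterion reaches only $m\approx n/2$. To cover the remaining range we prove a density theorem.

\begin{thm}\label{thm:density}
Let $2/n\le\alpha\le1/2$. Every bipartite graph of density at least $(1-2\eps)\alpha$ whose parts have size at least $2^{10\eps n}\alpha^{-n}$ contains $Q_n$.
\end{thm}

At density $1/2$ this asks for parts of size $2^{n+o(n)}$, which is optimal up to the $o(n)$ term. The previous bound was $2^{(2-c)n}$, with $c\approx0.037$~\cite{Tik}; the argument of~\cite{OAI} uses both colours of a colouring. For fixed $k\ge3$, Theorem~\ref{thm:density} also lowers the bound $O((2k)^n)$ on the $k$-colour Ramsey number of $Q_n$, which follows from~\cite{CFS}, to $(k+o(1))^n$.

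The red cube is supplied by the following theorem, in which it must use every vertex.

\begin{thm}\label{thm:spanning}
Let $G$ be a graph with $2^n$ vertices and minimum degree at least $2^{(1-\eps/4)n}$. If $e(X,Y)\ge(1/2+\eps)|X||Y|$ for all disjoint sets $X,Y$ of size at least $2^{(1-\eps)n}$, then $Q_n\subset G$.
\end{thm}

This is a deterministic version of the theorem of Alon and F\"uredi~\cite{AF} that the random graph $G(2^n,p)$ has a spanning cube for fixed $p>1/2$. (For random graphs, Riordan~\cite{Rio} showed that $p>1/4$ suffices.) Our methods need a density margin on one side of $1/2$, and do not determine $r(Q_n,Q_n)$.

Here is an outline of the proof. In Section~\ref{sec:partition} we cut $Q_n$ into cells of small diameter, so that each vertex has neighbours in few cells. In Section~\ref{sec:embed} we give each cell some random host vertices, called its \emph{guards}, and map each even vertex of the cube to a common neighbour of the guards of the cells next to it. The neighbours of an odd vertex then have common neighbours, namely the guards of its cell. Their images reveal so little about those guards that they must have very many common neighbours, evenly spread over the host graph, and Hall's theorem completes the embedding. This gives Theorem~\ref{thm:density} in Section~\ref{sec:density}. The embedding can be made to miss only a polynomially small fraction of the host, and in Section~\ref{sec:spanning} we absorb the missed vertices to prove Theorem~\ref{thm:spanning}. Section~\ref{sec:proof} contains the deduction of Theorems~\ref{thm:main} and~\ref{thm:general}.

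Several of these ideas come from~\cite{OAI}: random centres in the cube, hidden host vertices whose conditional distribution is used as a fractional matching, injections with nearly independent values, moment estimates transferred through the local lemma, and the balancing of loads by duality. We use no result of that paper, and prove the versions that we need. A related block embedding appears in~\cite{Tik}, and the absorbing method is due to R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. What we add is a partition that is independent of the host graph, an embedding lemma for a single colour that wastes almost no vertices, and absorbers for the cube.

\medskip
\noindent\textbf{Notation:} Logarithms are to base $2$. For a set or tuple $S$ of vertices of a host graph $G$, we write $\Gamma(S)$ for its common neighbourhood, with $\Gamma(\emptyset)=V(G)$. A vertex of $Q_n$ is \emph{even} or \emph{odd} according to its coordinate sum, and $e_1,\dots,e_n$ are the unit vectors. We fix
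\[
\tau:=n^{-21}\qquad\text{and}\qquad s:=\lceil n^{7/8}\rceil,
\]
and often use that $s\log n=o(\eps n)$.

\section{A partition of the cube}\label{sec:partition}

If $Q_n$ is divided into small subcubes, then the $n$ neighbours of a vertex lie in almost $n$ different parts. This section shows that rounder parts do much better.

\begin{prop}\label{prop:partition}
The vertices of $Q_n$ can be partitioned into cells of diameter at most $2n^{3/4}$, in such a way that the neighbours of any vertex lie in at most $n^{3/4}(\log n)^4$ cells.
\end{prop}

We shall use balls around random centres. There will be places with no centre nearby, or with too many, but they form small clusters, and each cluster can be made into a cell. Write $B_r(y)$ for the Hamming ball of radius $r$ about $y$, and $b_r$ for its size.

\begin{lemma}\label{lem:overlap}
If $r\le2n^{3/4}$ and $y,y'$ are at distance $d$, then $|B_r(y)\cap B_r(y')|\le8^{-d}b_r$.
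\end{lemma}

\begin{proof}
Assume that $d\ge1$. Every vertex disagrees with $y$ or with $y'$ in at least half of the $d$ coordinates where they differ. A uniformly random element of $B_r(y)$ disagrees with $y$ in $j$ given coordinates with probability at most $(r/n)^j$. The intersection therefore has size at most $2\cdot2^d(r/n)^{d/2}b_r\le8^{-d}b_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
Set
\[
r=\lfloor n^{3/4}\rfloor,\qquad k=\lceil\sqrt n\,\rceil,\qquad \lambda=\sqrt n(\log n)^2,\qquad \ell=n^{3/4}(\log n)^3.
\]
Make each vertex a \emph{centre} independently with probability $\pi=\lambda/b_r$. Call $y$ \emph{uncovered} if $B_r(y)$ contains no centre, \emph{crowded} if $B_{r+1}(y)$ contains more than $\ell$ centres, and \emph{bad} if it is either. Join two bad vertices when their distance is at most $4$, and call the resulting components \emph{clusters}.

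We claim that with high probability every cluster has diameter less than $4k$. Otherwise there are bad vertices $y_0,\dots,y_k$ such that the distance from $y_0$ to $y_i$ lies in $\{4i-3,\dots,4i\}$ for each $i\in[k]$. There are at most $2^n(n+1)^{4k^2}\le e^{9n\log n}$ sequences with these distances. Fix one, and note that $y_i$ and $y_j$ are at distance at least $|i-j|$.

By Lemma~\ref{lem:overlap}, any $h$ of the balls $B_r(y_1),\dots,B_r(y_k)$ have a union of size at least $hb_r/2$. So the probability that at least $k/2$ of $y_1,\dots,y_k$ are uncovered is at most $2^ke^{-\lambda k/4}$.

Next let $j(z)$ be the number of $i\in[k]$ with $z\in B_{r+1}(y_i)$, and let $X$ be the sum of $j(z)$ over all centres $z$. Classifying $z$ by the first and last such index, Lemma~\ref{lem:overlap} gives
\[
\sum_{z:\,j(z)\ge1}2^{j(z)}\le\sum_{1\le i\le i'\le k}2^{i'-i+1}8^{-(i'-i)}b_{r+1}\le3kb_{r+1}.
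\]
Since $b_{r+1}\le2n^{1/4}b_r$, it follows that $\Ex\,2^X\le\exp(6k\lambda n^{1/4})$. If at least $k/2$ of $y_1,\dots,y_k$ are crowded then $X\ge\ell k/2$, and by Markov's inequality this has probability at most $e^{-\lambda k}$. As $\lambda k\ge n(\log n)^2$, the claim follows from the union bound.

Fix centres for which the claim holds. For each cluster, form a cell from the vertices within distance $1$ of it; these cells are disjoint. Assign each remaining vertex to a centre within distance $r$, and let the vertices assigned to one centre form a cell. Every cell has diameter at most $\max\{4k+2,2r\}\le2n^{3/4}$. If $y$ is bad, then its neighbours lie in one cell. If not, then they meet at most one cell of the first kind, by the definition of a cluster, and at most $\ell$ of the second kind.
\end{proof}

\section{An embedding lemma for subgraphs of the cube}\label{sec:embed}

In this section $G$ is a graph with at most $2^{n^{3/2}}$ vertices, $A$ and $B$ are disjoint sets of its vertices, and $1/n\le p\le1$. For $\g\in B^s$ and $J\subset[s]$, let $\g^{-J}$ be obtained from $\g$ by deleting the entries indexed by $J$.

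\begin{defn}\label{def:typical}
A tuple $\g\in B^s$ is \emph{typical} for a set $Y\subset A$ if
\begin{equation}\label{eq:typical}
|\Gamma(\g)\cap Y|\ge p^{|J|}\,|\Gamma(\g^{-J})\cap Y|\qquad\text{for every }J\subset[s].
\end{equation}
The set $Y$ is \emph{admissible} if $|Y|\ge2^{3n/4}$ and a uniformly random $\g\in B^s$ is typical for $Y$ with probability at least $1-2^{-n^{0.76}}$. For admissible $Y$, let $\mu_{\g,Y}$ be the uniform probability measure on $\Gamma(\g)\cap Y$ if $\g$ is typical for $Y$, and the zero measure otherwise. Let $\mu_Y$ be the average of $\mu_{\g,Y}$ over $\g\in B^s$.
\end{defn}

Taking $J=[s]$ in~\eqref{eq:typical} shows that, for every $v$,
\begin{equation}\label{eq:atoms}
\mu_{\g,Y}(v)\le p^{-s}/|Y|\le2^{-2n/3}.
\end{equation}
Both of our embedding theorems will follow from the next statement.

\begin{prop}\label{prop:embed}
Let $F$ be an induced subgraph of $Q_n$, with even vertices $E$ and odd vertices $O$, and for each $y\in E$ let $Y_y$ be a random admissible set. Suppose that
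\begin{itemize}
\item[$(a)$] $\sum_{y\in E}\Ex\,\mu_{Y_y}(v)\le1-\tau$ for every $v\in A$;
\item[$(b)$] $|B|\ge(1+\tau)|O|$ and $|B|p^n\ge2^{\eps n}$.
\end{itemize}
Then there is an embedding $\varphi$ of $F$ into $G$ such that $\varphi(O)\subset B$, and $\varphi(y)$ belongs to a possible value of $Y_y$ for each $y\in E$.
\end{prop}

We first analyse a model in which the even vertices choose their images without regard to collisions. The following lemma lets us replace these choices by an injection.

\begin{lemma}\label{lem:injection}
Let $\mu_1,\dots,\mu_T$ be probability measures on $A$, with $T\le2^n$. Suppose that $\mu_i(v)\le2^{-2n/3}$ and $\sum_i\mu_i(v)\le1-\tau/2$ for all $i$ and $v$. Then there is a random injection $\varphi\colon[T]\to A$ such that
\[
\Pr\big(\varphi(i)=v_i\text{ for all }i\in I\big)\le2\prod_{i\in I}\mu_i(v_i)
\]
for every $I\subset[T]$ with $|I|\le n^{25}$ and every choice of vertices $v_i\in A$.
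\end{lemma}

\begin{proof}
Put $\delta=2^{-n/10}$ and $\beta=5\cdot2^{-2n/3}/\tau$. We choose $\varphi(1),\varphi(2),\dots$ in turn, using weights that start at $w_0\equiv1$. At step $t$, let $Z_t=\sum_v\mu_t(v)w_{t-1}(v)$. If $Z_t<1-\delta$, halt, and leave the weights unchanged from then on. Otherwise set $\varphi(t)=v$ with probability $h_t(v)=\mu_t(v)w_{t-1}(v)/Z_t$, and put
\[
w_t(\varphi(t))=0,\qquad w_t(v)=\frac{w_{t-1}(v)}{1-h_t(v)}\quad\text{for }v\ne\varphi(t).
\]
A used vertex has weight zero, so is not used again. By induction on $t$, an unused vertex satisfies
\[
\frac1{w_t(v)}=1-\sum_{i\le t}\frac{\mu_i(v)}{Z_i}\ge\frac\tau4,
\]
and $h_t(v)\le\beta$ always. Each $w_t(v)$ is a martingale. Hence so is $\sum_v\mu_i(v)w_t(v)$, for fixed $i$. This martingale starts at $1$, and in one step it falls by at most $4\cdot2^{-2n/3}/\tau\le\beta$ and rises by at most $4\cdot2^{-2n/3}/(\tau(1-\beta))\le\beta$. By Azuma's inequality, the process halts with probability at most $2^n\exp\big(-\delta^2/(2^{n+1}\beta^2)\big)=o(1)$.

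Now fix $I$. We may assume that the $v_i$ are distinct and that $\mu_i(v_i)>0$. Let $M_t=0$ if the process has halted by step $t$, and otherwise let
\[
M_t=\prod_{i\in I,\,i\le t}\frac{\mathbf 1[\varphi(i)=v_i]}{\mu_i(v_i)}\prod_{i\in I,\,i>t}w_t(v_i).
\]
If $t\notin I$, then the conditional expectation of $M_t$ given the past is at most $M_{t-1}$, because $1-\sum_ih_t(v_i)\le\prod_i(1-h_t(v_i))$. If $t\in I$, then it is at most $(1-\delta)^{-1}(1-\beta)^{-|I|}M_{t-1}$. Thus $\Ex M_T\le1+o(1)$, and the lemma follows on conditioning the process not to halt.
\end{proof}

We also need the Lov\'asz local lemma, in the form of~\cite[Theorem~2.1]{HSS}, and a moment bound. Both concern functions of a family of independent random variables.

\begin{lemma}\label{lem:LLL}
Suppose that each of finitely many bad events has probability at most $q$ and shares a variable with at most $L$ bad events, where $4qL\le1$. Then with positive probability no bad event occurs. Moreover, if $f\ge0$ shares a variable with at most $D$ bad events, then $\Ex[f\mid\text{no bad event occurs}]\le(1-2q)^{-D}\,\Ex f$.
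\end{lemma}

\begin{lemma}\label{lem:moments}
Let $(f_a)$ be a finite family of functions with values in $[0,\theta]$, each sharing a variable with at most $L$ members of the family. Then $\Ex\big(\sum_af_a\big)^k\le\big(\sum_a\Ex f_a+kL\theta\big)^k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Fix $a_1,\dots,a_{k-1}$ and put $P=f_{a_1}\cdots f_{a_{k-1}}$. All but at most $kL$ of the $f_a$ are independent of $P$, so $\sum_a\Ex[Pf_a]\le\big(\sum_a\Ex f_a+kL\theta\big)\Ex P$. Sum over $a_1,\dots,a_{k-1}$ and use induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:embed}]
Fix the partition of Proposition~\ref{prop:partition}, and set
\[
K=\lceil12/\eps\rceil,\qquad L=2^{n^{3/4}(\log n)^2},\qquad\theta=2^{-\eps n/2},\qquad k=n^{23}.
\]

\noindent\textbf{Step 1: The model.} Give each cell $K$ \emph{guards}, each uniformly distributed on $B$. For $y\in E$, list the guards of all cells that contain a neighbour of $y$. The list has length at most $Kn^{3/4}(\log n)^4\le s$. Extend it to a tuple $\g_y\in B^s$ by adding uniformly random vertices that are used only by $y$. All of these vertices and all of the sets $Y_y$ are chosen independently.

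Put $\mu_y=\mu_{\g_y,Y_y}$, and call $y$ \emph{typical} if $\g_y$ is typical for $Y_y$. If $y$ is typical, draw $U_y$ from $\mu_y$, using one further independent random variable. If not, leave $U_y$ undefined. We write $\Pr$ and $\Ex$ for probability and expectation in this model.

The variables \emph{of} $y\in E$ are those used to determine $U_y$, and the variables of $x\in O$ are those of its neighbours in $F$. Two vertices share a variable only if their distance is at most $2n^{3/4}+4$. So each vertex shares a variable with at most $L$ vertices.

\medskip
\noindent\textbf{Step 2: Embedding the even vertices.} Let $\Pr^*$ denote the model conditioned on every $y\in E$ being typical. Apply Lemma~\ref{lem:LLL} with $q=2^{-n^{0.76}}$. Since $n^{25}Lq=o(1)$, we find that $\Pr^*$ is well defined, and that $\Ex^*f\le2\,\Ex f$ whenever $f\ge0$ depends only on the variables of at most $n^{25}$ even vertices.

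Fix $v\in A$. Expanding the $k$th power, and then using Lemma~\ref{lem:moments}, \eqref{eq:atoms} and $(a)$, we get
\[
\Ex^*\Big(\sum_y\mu_y(v)\Big)^k\le2\,\Ex\Big(\sum_y\mu_y(v)\Big)^k\le2(1-0.9\tau)^k.
\]
As $\tau k=n^2$, Markov's inequality gives $\Pr^*\big(\sum_y\mu_y(v)>1-\tau/2\big)\le2e^{-0.4n^2}$. So with $\Pr^*$-probability at least $1/2$ we have $\sum_y\mu_y(v)\le1-\tau/2$ for every $v\in A$.

Sample the measures $(\mu_y)$ from $\Pr^*$ conditioned on this event, and then apply Lemma~\ref{lem:injection} to them. The result is a random injection $\varphi\colon E\to A$, whose law we denote by $\Pr'$. Each of the two conditionings and the lemma costs a factor of at most $2$. Therefore
\begin{equation}\label{eq:transfer}
\Pr'\big(\varphi(y)=u_y\text{ for all }y\in W\big)\le8\,\Pr\big(U_y=u_y\text{ for all }y\in W\big)
\end{equation}
for every $W\subset E$ with $|W|\le n^{25}$ and every $u\in A^W$. In particular, $\varphi(y)$ lies in a possible value of $Y_y$.

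\medskip
\noindent\textbf{Step 3: The guards are hard to guess.} We return to the model. Fix $x\in O$, let $W\subset E$ be its set of neighbours in $F$, and let $g_1,\dots,g_K$ be the guards of its cell. Put $U=(U_y)_{y\in W}$, and say that $U$ is defined if all of its entries are. For $u\in A^W$ with $\Pr(U=u)>0$, let
\[
H(u)=\big\{v\in B:\Pr\big(v\in\{g_1,\dots,g_K\}\mid U=u\big)\ge\theta\big\},
\]
and for other $u$ let $H(u)=\emptyset$. Note that $|H(u)|\le K/\theta$.

Let $J\subset[K]$, and condition on all the sets $Y_y$, and on all guards and added vertices except $(g_j)_{j\in J}$. We claim that, under any such conditioning,
\begin{equation}\label{eq:guess}
\Pr\big(U\text{ is defined and }g_j\in H(U)\text{ for all }j\in J\big)\le\xi^{|J|},\qquad\text{where }\xi=2^{-\eps n/3}.
\end{equation}
To see this, for $y\in W$ let $C_y$ be the common neighbourhood in $Y_y$ of the entries of $\g_y$ other than $(g_j)_{j\in J}$. This set is fixed by the conditioning. We may assume that it is non-empty, since otherwise $U_y$ is undefined. Let $\rho$ be the uniform probability measure on $\prod_{y\in W}C_y$. By~\eqref{eq:typical}, and since $|W|\le n$, for any values of $(g_j)_{j\in J}$ the probability that $U=u$ is at most $p^{-n|J|}\rho(u)$. The left-hand side of~\eqref{eq:guess} is therefore at most
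\[
\sum_up^{-n|J|}\rho(u)\Big(\frac{|H(u)|}{|B|}\Big)^{|J|}\le\Big(\frac{K}{\theta|B|p^n}\Big)^{|J|}\le\xi^{|J|},
\]
by $(b)$, as claimed.

If $U$ is defined, let $c_x$ be the first of $g_1,\dots,g_K$ that is not in $H(U)$, provided that there is one. For $u$ with $\Pr(U=u)>0$, put
\[
\nu_x^u(v)=\Pr(c_x=v\mid U=u).
\]
Each guard $g_j$ is adjacent to every entry of $U$, so $\nu_x^u$ is supported on $\Gamma(u)\cap B$. By the definition of $H(u)$ we have $\nu_x^u(v)\le\theta$. Let $\nu_x=\nu_x^U$ when $U$ is defined, and $\nu_x=0$ otherwise.

If $c_x=v$, then either $g_1=v$, or $g_j=v$ for some $j\ge2$ and $g_1\in H(U)$. Hence~\eqref{eq:guess}, with $J=\{1\}$, gives
\begin{equation}\label{eq:mean}
\Ex\,\nu_x(v)=\Pr(c_x=v)\le\frac{1+K\xi}{|B|}.
\end{equation}
With $J=[K]$, it shows that the probability that $U$ is defined but $c_x$ is not is at most $\xi^K\le2^{-4n}$. By Markov's inequality,
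\begin{equation}\label{eq:mass}
\Pr\big(U\text{ is defined and }\nu_x(B)<1-2^{-n}\big)\le2^{-3n}.
\end{equation}

\medskip
\noindent\textbf{Step 4: Embedding the odd vertices.} For $x\in O$, let $\nu_x'=\nu_x^u$, where $u$ is the restriction of $\varphi$ to the neighbours of $x$. This is well defined by~\eqref{eq:transfer}. By~\eqref{eq:transfer} and~\eqref{eq:mass}, with $\Pr'$-probability $1-o(1)$ we have $\nu_x'(B)\ge1-2^{-n}$ for every $x\in O$.

Fix $v\in B$. By~\eqref{eq:mean} and $(b)$, we have $\sum_x\Ex\,\nu_x(v)\le1-0.9\tau$. A product of $k$ factors $\nu_x'(v)$ depends on at most $kn\le n^{25}$ values of $\varphi$. Since $kL\theta\le\tau/10$, it follows from~\eqref{eq:transfer} and Lemma~\ref{lem:moments} that
\[
\Ex'\Big(\sum_x\nu_x'(v)\Big)^k\le8\,\Ex\Big(\sum_x\nu_x(v)\Big)^k\le8(1-0.8\tau)^k.
\]
As in Step~2, with probability $1-o(1)$ we have $\sum_x\nu_x'(v)\le1-\tau/2$ for every $v\in B$.

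Fix $\varphi$ with both of these properties. If $S\subset O$, and $T$ is the union of the supports of the measures $\nu_x'$ with $x\in S$, then
\[
(1-2^{-n})|S|\le\sum_{x\in S}\nu_x'(T)\le(1-\tau/2)|T|,
\]
so $|T|\ge|S|$. By Hall's theorem there are distinct vertices $\varphi(x)$ in the supports of the $\nu_x'$. Each $\varphi(x)$ lies in $B$ and is adjacent to the images of all neighbours of $x$, so $\varphi$ is the required embedding.
\end{proof}

\section{Cubes in dense bipartite graphs}\label{sec:density}

In an arbitrary dense graph, most tuples need not be typical. We use dependent random choice (see~\cite{FS}) to pass to a subset in which they are.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Put $q=(1-2\eps)\alpha$, $p=(1-4\eps)\alpha$ and $M=\lceil2^{10\eps n}\alpha^{-n}\rceil$. By averaging, we may assume that the parts $A$ and $V$ of our graph both have size $M$, and that its density is at least $q$. Let $h_j$ be the proportion of pairs $(T,\g)\in A^s\times V^j$ in which every entry of $T$ is adjacent to every entry of $\g$. Thus
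\[
h_j=\Ex_T\Big(\frac{|\Gamma(T)|}{M}\Big)^j=\Ex_\g\Big(\frac{|\Gamma(\g)\cap A|}{M}\Big)^s.
\]
Jensen's inequality gives $h_s\ge h_1^s\ge q^{s^2}$, and also $h_{s-j}\le h_s^{1-j/s}\le q^{-js}h_s$ for $0\le j\le s$.

Choose $(T,\g)$ uniformly among the pairs counted by $h_s$. The probability of a given $\g$ is proportional to $|\Gamma(\g)\cap A|^s$. So~\eqref{eq:typical} fails for $Y=A$ and a given set $J$ of size $j\ge1$ with probability at most
\[
\frac{p^{js}h_{s-j}}{h_s}\le\Big(\frac pq\Big)^{js}\le e^{-2\eps js}.
\]
Since $\eps s\ge n^{55/72}$ and $55/72>0.76$, the probability that $\g$ is not typical for $A$ is at most
\[
\big(1+e^{-2\eps s}\big)^s-1\le\tfrac14\cdot2^{-n^{0.76}}.
\]
Also, $|\Gamma(T)|<q^sM/2$ with probability at most $(q^s/2)^s/h_s\le2^{-s}$.

Given $T$, the tuple $\g$ is uniformly distributed on $\Gamma(T)^s$. By Markov's inequality we can therefore fix $T$ such that $B=\Gamma(T)$ has size at least $q^sM/2$, and $A$ is admissible with respect to $B$ and $p$.

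Apply Proposition~\ref{prop:embed} with $F=Q_n$ and $Y_y=A$ for every $y$. Recall that $q\ge p\ge1/n$ and $s\log n=o(\eps n)$, and note that $M\ge2^{n+10\eps n}$. By~\eqref{eq:atoms}, the sum in $(a)$ is at most $2^np^{-s}/M\le1/2$. Moreover $|B|\ge2^n$, and
\[
|B|p^n\ge\tfrac12\,q^s\,2^{10\eps n}(1-4\eps)^n\ge2^{\eps n},
\]
because $(1-4\eps)^n\ge2^{-6\eps n}$. So $(b)$ holds as well, and the graph contains $Q_n$.
\end{proof}

\section{Spanning cubes}\label{sec:spanning}

Throughout this section $G$ satisfies the hypotheses of Theorem~\ref{thm:spanning}, and
\[
N=2^n,\qquad M=2^{(1-\eps)n},\qquad p=(1+\eps)/2.
\]
The plan is to set aside a few vertices as absorbers, and to cut corresponding holes in the cube. We embed the rest of the cube by Proposition~\ref{prop:embed}, leaving one unused vertex for each absorber, and then fill the holes. The density hypothesis enters only through the following lemma.

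\begin{lemma}\label{lem:few}
If $|Y|\ge2^{(1-\eps/2)n}$, then fewer than $M$ vertices of $G$ have fewer than $p|Y|$ neighbours in $Y$.
\end{lemma}

\begin{proof}
Suppose that $X$ is a set of $\lceil M\rceil$ such vertices. Then $|Y\setminus X|\ge(1-\eps/2)|Y|\ge M$, so $e(X,Y\setminus X)\ge(1/2+\eps)(1-\eps/2)|X||Y|\ge p|X||Y|$, a contradiction.
\end{proof}

The next lemma says that the image of an even vertex can be given almost any prescribed distribution, as long as it is well spread.

\begin{lemma}\label{lem:balance}
Let $A,B\subset V(G)$ be disjoint, with $|B|\ge N/4$. Let $w$ be a probability measure on $A$ with $w(v)\le2^{-(1-0.3\eps)n}$ for all $v$. Then there is a random admissible subset $Y$ of the support of $w$ such that $\Ex\,\mu_Y(v)\le(1+\tau)w(v)$ for every $v\in A$.
\end{lemma}

\begin{proof}
We first show that every $Y\subset A$ with $|Y|\ge2^{(1-\eps/3)n}$ is admissible. Choose $\g\in B^s$ uniformly, and for $I\subset[s]$ let $Y_I$ be the set of common neighbours in $Y$ of the entries indexed by $I$. By Lemma~\ref{lem:few}, except with probability at most $s2^sM/|B|\le2^{-n^{0.76}}$, we have
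\[
|Y_{I\cup\{i\}}|\ge p|Y_I|\qquad\text{whenever }i\notin I\text{ and }|Y_I|\ge2^{(1-\eps/2)n}.
\]
In that case, induction on $|I|$ gives $|Y_I|\ge p^{|I|}|Y|\ge2^{(1-\eps/2)n}$ for every $I$. The displayed inequality then holds for all $I$ and $i\notin I$, so $\g$ is typical for $Y$.

By the minimax theorem, it now suffices to find, for each $f\colon A\to[0,\infty)$, an admissible subset $Y$ of the support of $w$ with
\[
\sum_vf(v)\mu_Y(v)\le(1+\tau)\sum_vf(v)w(v).
\]
Let $Y$ consist of those vertices in the support at which $f$ is at most the right-hand side. The inequality holds because $\mu_Y$ is supported on $Y$ and has total mass at most $1$. By Markov's inequality $w(Y)\ge\tau/2$, so $|Y|\ge2^{(1-\eps/3)n}$ and $Y$ is admissible.
\end{proof}

Call a vertex \emph{rich} if its degree is at least $N/2$, and \emph{poor} otherwise. By Lemma~\ref{lem:few}, fewer than $M$ vertices are poor. Choosing each rich vertex independently with probability $1/10$, and using Chernoff's inequality, we obtain a set $A_0$ of rich vertices such that
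\begin{equation}\label{eq:A0}
N/20\le|A_0|\le N/9\qquad\text{and}\qquad|\Gamma(v)\cap A_0|\ge\tfrac1{20}\,2^{(1-\eps/4)n}\quad\text{for all }v\in V(G).
\end{equation}
Fix $A_0$, and put $k=\lceil4\log n\rceil$.

\begin{defn}
A \emph{switch} is a sequence $(T_1,\dots,T_n)$ of disjoint $k$-sets of vertices with $|\Gamma(T_i\cup T_j)\cap A_0|\ge N/n^9$ for all $i,j\in[n]$. It \emph{accepts} a vertex $v$ if $v$ has a neighbour in every $T_i$. An \emph{absorber} consists of switches $S_1,\dots,S_n$ and vertices $a_1,\dots,a_{n-1}$, using $n^2k+n-1$ distinct vertices in all, such that:
\begin{itemize}
\item[$(i)$] $a_h$ is accepted by both $S_h$ and $S_{h+1}$, for each $h\in[n-1]$;
\item[$(ii)$] every rich vertex is accepted by at least one of $S_1,\dots,S_n$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:absorber}
Every set $W$ of at least $7N/8$ rich vertices contains an absorber.
\end{lemma}

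\begin{proof}
Choose all $n^2k+n-1$ vertices independently and uniformly from $W$. With high probability they are distinct. Expose the at most $2k$ vertices of a set $T_i\cup T_j$ one at a time. By Lemma~\ref{lem:few}, except with probability at most $2kM/|W|$, each of them is adjacent to at least half of the common neighbourhood in $A_0$ of the previous ones. Since $2^{-2k}|A_0|\ge N/n^9$, with high probability all of $S_1,\dots,S_n$ are switches.

A rich vertex is adjacent to at least $3/8$ of $W$, so a given $S_h$ fails to accept it with probability at most $n(5/8)^k\le n^{-3/2}$. Hence $(i)$ fails with probability at most $2n^{-1/2}$, and $(ii)$ fails with probability at most $Nn^{-3n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanning}]
Let $R=2\lfloor N/n^{20}\rfloor$. Each absorber has at most $n^3$ vertices. So by~\eqref{eq:A0} and Lemma~\ref{lem:absorber}, we can greedily find $R$ disjoint absorbers among the rich vertices outside $A_0$.

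\medskip
\noindent\textbf{Step 1: Cutting the holes.} Greedily choose at least $N/n^5$ even vertices of $Q_n$, called \emph{sites}, at pairwise distances at least $6$. We delete some vertices of the cube, and give some even vertices a \emph{target} set, as follows. No site is used twice.
\begin{itemize}
\item[$(a)$] For each switch $(T_1,\dots,T_n)$ of each absorber, take a site $z$. Delete $z$ and its $n$ neighbours, and for $i\ne j$ give $z+e_i+e_j$ the target $\Gamma(T_i\cup T_j)\cap A_0$.
\item[$(b)$] For each set $T_i$ of each switch, take $k-1$ sites. For each of these sites $z$, delete $z+e_1$, and give each neighbour of $z+e_1$ the target $\Gamma(T_i)\cap A_0$.
\item[$(c)$] For each poor vertex $v$, take a site $z$. Delete $z+e_1$, and give each of its neighbours the target $\Gamma(v)\cap A_0$.
\end{itemize}
This uses at most $Rn^3+M\le N/n^5$ sites. The balls of radius $2$ about the sites are disjoint, so no vertex receives two targets. Let $F$ be the subgraph induced by the remaining vertices of the cube, with even part $E$ and odd part $O$.

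For each absorber we deleted $n+n^2+n^2(k-1)=n^2k+n$ vertices, which is one more than the size of the absorber. For each poor vertex we deleted one vertex. Hence exactly $|E|+|O|+R$ rich vertices lie outside the absorbers. Partition them into sets $A\supset A_0$ and $B$ with
\[
|A|=|E|+R/2\qquad\text{and}\qquad|B|=|O|+R/2.
\]

\medskip
\noindent\textbf{Step 2: Embedding $F$.} If $y\in E$ has a target, let $w_y$ be the uniform probability measure on that target. Let $\lambda$ be the sum of these measures. At most $Rn^4$ vertices received a target in $(a)$ or $(b)$, and at most $nM$ in $(c)$. So, for every $v\in A$,
\[
\lambda(v)\le\frac{Rn^4}{N/n^9}+\frac{20nM}{2^{(1-\eps/4)n}}=o(1).
\]
Let $E'$ be the set of vertices of $E$ with no target, and note that $|E'|\ge N/4$. For $y\in E'$, define
\[
w_y(v)=\frac1{|E'|}\Big(\frac{|E|}{|A|}-\lambda(v)\Big)\qquad(v\in A).
\]
This is a probability measure, since $|E|/|A|=1-o(1)$ and $\lambda(A)=|E|-|E'|$. For every $v\in A$ we now have
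\[
\sum_{y\in E}w_y(v)=\frac{|E|}{|A|}\le1-\frac{R}{2N}\le1-2\tau.
\]
Every $w_y$ satisfies the hypothesis of Lemma~\ref{lem:balance}, and the random sets $Y_y$ given by that lemma satisfy condition $(a)$ of Proposition~\ref{prop:embed}. Condition $(b)$ holds because $R/2\ge\tau N$ and $|B|p^n\ge(1+\eps)^n/4\ge2^{\eps n}$. We obtain an embedding of $F$ into $G[A\cup B]$ that sends each vertex with a target into its target.

\medskip
\noindent\textbf{Step 3: Filling the holes.} Map each vertex deleted in $(c)$ to the corresponding poor vertex. Exactly $R$ vertices of $A\cup B$ are unused, and all are rich. Give one of them to each absorber.

Consider an absorber that has been given the vertex $v$, and choose $h_0$ such that $S_{h_0}$ accepts $v$. Assign $v$ to $S_{h_0}$, assign $a_h$ to $S_h$ for $h<h_0$, and assign $a_{h-1}$ to $S_h$ for $h>h_0$. Each switch $(T_1,\dots,T_n)$ now has its own vertex $a$, which it accepts. Map the site $z$ used for this switch in $(a)$ to $a$, and map $z+e_i$ to a neighbour of $a$ in $T_i$. Finally, map the $k-1$ vertices deleted for $T_i$ in $(b)$ to the other $k-1$ vertices of $T_i$.

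The resulting map is injective. The only edges between deleted vertices are the edges from $z$ to $z+e_i$ in $(a)$, and these are preserved by construction. The edges from deleted vertices to $F$ are preserved by the choice of targets. Thus $Q_n\subset G$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:proof}

If a colouring has no blue copy of $H$, then its red graph satisfies the density hypothesis of Theorem~\ref{thm:spanning}. It remains only to deal with vertices of very low red degree.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound is~\eqref{eq:good}. Write $\sigma=\sigma(H)$ and $M=\lceil2^{(1-\eps)n}\rceil$. The hypothesis implies that $H\subset K_{M,M}$, so $v(H)\le2M$ and $\sigma\le M$. Consider a colouring of the complete graph on $2^n+\sigma-1$ vertices, and let $X$ be the set of vertices of red degree less than $2\cdot2^{(1-\eps/4)n}$.

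\medskip
\noindent\textbf{Case 1: $|X|\ge\sigma$.} Take a proper $2$-colouring of $H$ with a class of size $\sigma$, and map that class injectively into $X$. Embed the other vertices of $H$ one at a time. The number of vertices that are already used, or are joined in red to the image of a neighbour of the current vertex, is at most
\[
2M+2^{\eps n/5}\cdot2\cdot2^{(1-\eps/4)n}<2^n.
\]
So the process succeeds, and there is a blue copy of $H$.

\medskip
\noindent\textbf{Case 2: $|X|<\sigma$.} Delete a set of $\sigma-1$ vertices containing $X$, and let $G$ be the red graph on the remaining $2^n$ vertices. Its minimum degree is at least $2\cdot2^{(1-\eps/4)n}-M\ge2^{(1-\eps/4)n}$. If two disjoint sets of size at least $M$ have blue density at least $1/2-\eps$ between them, then there is a blue copy of $H$. Otherwise $G$ satisfies the hypotheses of Theorem~\ref{thm:spanning}, and there is a red copy of $Q_n$.
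\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d=\lfloor n-n^{9/10}\rfloor$, so that $Q_m\subset Q_d$. Since $n$ is large, we have
\[
d+10d^{8/9}\le(1-\eps)n\qquad\text{and}\qquad\tfrac12-d^{-1/9}\le\tfrac12-\eps.
\]
By Theorem~\ref{thm:density}, applied in dimension $d$ with $\alpha=1/2$, every bipartite graph of density at least $1/2-\eps$ with parts of size at least $2^{(1-\eps)n}$ contains $Q_m$. Moreover $\Delta(Q_m)=m\le2^{\eps n/5}$ and $\sigma(Q_m)=2^{m-1}$. Theorem~\ref{thm:general} therefore gives $r(Q_m,Q_n)=2^n+2^{m-1}-1$.
\end{proof}

\end{document}
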